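\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\oT}{\overline{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}

\begin{document}
\title[Compressible flows with Laplacian viscosity]{On the global existence of regular solutions with large data for 2D and 3D compressible flows with degenerate Laplacian viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study isentropic compressible flow with pressure $A\rho^\gamma$ and viscous term $\nu\rho\Delta u$, in the whole space and on the torus. We prove that regular solutions of finite mass exist for all time. No smallness or symmetry is assumed, and the initial density may vanish on open sets. The result holds in $\R^3$ for $1<\gamma<13/9$, which includes diatomic gases, and in $\T^3$ for $1<\gamma\le 4/3$. For two-dimensional flows with integrable vorticity and for three-dimensional irrotational flows, it holds in the whole mass-subcritical range $1<\gamma<1+2/n$. Division by the density reveals a uniformly parabolic structure. From it we derive a breakdown criterion involving only a low Lebesgue norm of the density, so low that conservation of mass rules breakdown out. The main estimates concern the adjoint of the velocity equation and include an interaction Morawetz inequality. At the shallow water endpoint $n=\gamma=2$ we obtain the criterion but not global existence.
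\end{abstract}

\subjclass[2020]{35Q35, 76N10, 35B44, 35A09}
\keywords{Compressible viscous flow, degenerate viscosity, vacuum, large data, global regularity, adjoint method}
\maketitle
\tableofcontents

\section{Introduction}

Let $n=2$ or $3$. We consider a barotropic fluid in an $n$-dimensional domain $\Omega$, whose density $\rho\ge0$ and velocity $u\in\R^n$ obey
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\[3pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=\nu\rho\Delta u .
\end{cases}
\end{equation}
The kinematic viscosity $\nu>0$ is constant, and
\begin{equation}\label{pressure}
P=A\rho^\gamma,\qquad A>0,\quad \gamma>1 .
\end{equation}
We prescribe $(\rho,u)|_{t=0}=(\rho_0,u_0)$ and treat two problems:
\begin{itemize}
\item the Cauchy problem, $\Omega=\R^n$, with $(\rho,u)\to(0,0)$ as $|x|\to\infty$;
\item the periodic problem, $\Omega=\T^n=\R^n/\mathbb Z^n$.
\end{itemize}

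The term $\nu\rho\Delta u$ is one of the standard viscous terms of shallow water theory, where $n=\gamma=2$; see \cite{Gent,LPZ,Lions}. It degenerates at vacuum. It is not in divergence form, and \eqref{ns} has no energy inequality. For $\gamma=2$ there is the substitute
\begin{equation}\label{orenga}
\frac{d}{dt}\int_\Omega\Big(\frac12|u|^2+2A\rho\log\rho\Big)+\nu\int_\Omega|\nabla u|^2=\frac12\int_\Omega|u|^2\dv u .
\end{equation}
Orenga \cite{Orenga} used it to construct global weak solutions in two dimensions, under a smallness condition that absorbs the cubic term; see also \cite{CO}. Li--Pan--Zhu \cite{LPZ} constructed local classical solutions with vacuum. To our knowledge, whether smooth solutions of \eqref{ns} with general large data are global has been open for every $\gamma>1$, in both dimensions.

For other viscous terms the answer depends on the model. In three dimensions, smooth solutions can implode when the viscosities are constant \cite{MRRS}, in particular for $\gamma=7/5$ \cite{BCG}. They can also implode when the viscosities are proportional to $\rho^\delta$ with $\delta$ small \cite{CLZ}. Global regularity for large data is known in two dimensions for constant shear viscosity and a suitable density-dependent bulk viscosity \cite{VK,FJLL}. For a degenerate shear viscosity it has been proved under spherical or rotational symmetry \cite{CZZ,HMZ1,HLM}, and without symmetry when a Korteweg capillarity is added \cite{HMZ2,GHMZ}.

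We write $|f|_q=\|f\|_{L^q}$, $\|f\|_k=\|f\|_{H^k}$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $D(u)=\frac12(\nabla u+(\nabla u)^\top)$. An unmarked $\int$ is a spatial integral. For $n=2$ we set $u^\perp=(-u_2,u_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl u=\partial_1u_2-\partial_2u_1$.

Our formulation of the problem follows the work of S.~Zhu \cite{Zhu} on breakdown for viscosities proportional to $\rho^\delta$, $0<\delta<1$; see also \cite{LPZ}. There the momentum equation is divided by a power of the density, so that the viscous operator has constant coefficients. The velocity is estimated with a weight other than $\rho$, and the transported quantities are controlled by $D(u)$. For \eqref{ns} this division gives, with $\phi=\frac{A\gamma}{\gamma-1}\rho^{\gamma-1}$,
\begin{equation}\label{sys}
\begin{cases}
\phi_t+u\cdot\nabla\phi+(\gamma-1)\phi\dv u=0,\\[3pt]
u_t+u\cdot\nabla u+\nabla\phi=\nu\Delta u .
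\end{cases}
\end{equation}
In \cite{Zhu} a bound on $D(u)$ is a hypothesis. We show that for \eqref{sys} the adjoint method removes every such hypothesis, in a range of $\gamma$.

\subsection{Cauchy problem with vacuum}
The definition and the local theory below apply to both $\R^n$ and $\T^n$.

\begin{definition}
A pair $(\rho,u)$ is a regular solution of \eqref{ns} in $[0,T]\times\Omega$ if
\begin{itemize}
\item[(A)] $\rho\ge0$ and $\rho^{\gamma-1}\in C([0,T];H^3)$;
\item[(B)] $u\in C([0,T];H^3)\cap L^2([0,T];H^4)$;
\item[(C)] $(\phi,u)$ solves \eqref{sys} in $[0,T]\times\Omega$, the vacuum region included.
\end{itemize}
\end{definition}

The next result is in \cite{LPZ} for $\Omega=\R^2$ and $\gamma=2$. The standard argument for the general case is recalled in the Appendix.

\begin{theorem}\label{local}
Let $\gamma>1$ and
\begin{equation}\label{data}
\rho_0\ge0,\qquad \rho_0\in L^1(\Omega),\qquad (\rho_0^{\gamma-1},u_0)\in H^3(\Omega).
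\end{equation}
There is a unique regular solution on a maximal interval $[0,\oT)$, and $|\rho(t)|_1=|\rho_0|_1$. If $\oT<\infty$, then $\|(\phi,u)(t)\|_3$ is unbounded on $[0,\oT)$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{cauchy}
Let $\Omega=\R^n$ and assume \eqref{data}. Then $\oT=\infty$ in each of the following cases:
\begin{itemize}
\item[(i)] $n=3$ and $1<\gamma<\frac{13}{9}$;
\item[(ii)] $n=2$, $\curl u_0\in L^1(\R^2)$ and $1<\gamma<2$;
\item[(iii)] $n=3$, $\curl u_0=0$ and $1<\gamma<\frac53$.
\end{itemize}
More generally, drop the upper bound on $\gamma$, and let $p$ be finite with $p>\frac94$ in {\rm(i)}, $p>1$ in {\rm(ii)}, and $p>\frac32$ in {\rm(iii)}. If $\oT<\infty$, then
\begin{equation}\label{crit}
\limsup_{t\to\oT}\,|\rho^{\gamma-1}(t)|_p=\infty .
\end{equation}
\end{theorem}

The first assertion follows from the second by taking $p=1/(\gamma-1)$, because mass is conserved.

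\begin{remark}
No condition is placed on the size of the data or on $\nu$. Case (i) contains $\gamma=7/5$, for which the system with constant dynamic viscosities has imploding solutions \cite{BCG}. The proof uses the form $\nu\rho\Delta u$ in an essential way, and we make no claim about viscous terms in divergence form.
\end{remark}

\begin{remark}
System \eqref{sys} is invariant under
\begin{equation}\label{scaling}
(\phi,u)(t,x)\mapsto(\lambda^2\phi,\lambda u)(\lambda^2t,\lambda x),
\end{equation}
and the mass is subcritical exactly when $\gamma<1+2/n$. Cases (ii) and (iii) cover this whole range. We do not settle the critical case $n=\gamma=2$. There \eqref{crit} shows that breakdown forces the $L^p$ norm of the depth to be unbounded for every $p>1$. In particular the potential energy would be unbounded.
\end{remark}

\subsection{Periodic problem}

\begin{theorem}\label{periodic}
Let $\Omega=\T^n$ and assume \eqref{data}. Then $\oT=\infty$ in each of the following cases:
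\begin{itemize}
\item[(i)] $n=3$ and $1<\gamma\le\frac43$;
\item[(ii)] $n=2$ and $1<\gamma<2$;
\item[(iii)] $n=3$, $\curl u_0=0$ and $1<\gamma<\frac53$.
\end{itemize}
Without the upper bound on $\gamma$, if $\oT<\infty$ then \eqref{crit} holds for every finite $p$ with $p\ge3$ in {\rm(i)}, $p>1$ in {\rm(ii)}, and $p>\frac32$ in {\rm(iii)}.
\end{theorem}

Section 2 describes the structures we use and the strategy. Section 3 rescales a hypothetical singularity and introduces the adjoint problem. Theorems \ref{cauchy} and \ref{periodic} are proved in Sections 4 and 5. The Appendix states the standard results that we quote.

\section{Reformulation and main strategy}

After rescaling $t$, $u$ and $A$, we assume from now on that $\nu=1$.

\subsection{Burgers structure}
By $\eqref{sys}_2$, all components of $u$ satisfy the same scalar drift-diffusion equation, forced by the gradient of $\phi\ge0$. The unweighted energy estimate produces the cubic term in \eqref{orenga}. A term of the same kind occurs in the weighted estimates of \cite{Zhu}, where it is controlled by the assumed bound on $D(u)$. This term vanishes if the weight $m$ solves the adjoint equation
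\[
m_t+\dv(mu)+\Delta m=0 .
\]

\subsection{Effective flux structure}
Following Hoff \cite{Hoff} and Lions \cite{Lions}, put $G=\dv u-\phi$ and $\omega=\curl u$. Since $\phi_t=-\dv(\phi u)+(2-\gamma)\phi\dv u$, system \eqref{sys} gives
\begin{equation}\label{flux}
\begin{cases}
G_t-\Delta G=\dv(\phi u-u\cdot\nabla u)+(\gamma-2)\phi\dv u,\\[3pt]
\omega_t-\Delta\omega=-\curl(u\cdot\nabla u),\\[3pt]
\phi_t+u\cdot\nabla\phi=-(\gamma-1)\phi(G+\phi).
\end{cases}
\end{equation}

\subsection{Main strategy}
Structure \eqref{flux} shows that the velocity is unbounded at a singularity. We rescale so that its maximum is of order one, as in \cite{KNSS}, and solve the adjoint equation backward from a point where this size is attained. The mean velocity $\int mu$ changes only through the force $\int\phi\nabla m$. The rescaled $\phi$ is small, but it acts for a very long time. We must show that its effect does not accumulate.

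The weighted energy estimate bounds $\iint m|\nabla u|^2$. The entropy identity for $m$ turns this into a bound on the time integral of the Fisher information of $m$, which grows only like the square root of time. This is enough on $\T^3$ when $p\ge3$. On $\R^3$ we add an interaction Morawetz estimate, which shows that $m$ spreads out, and we reach $p>9/4$. When the vorticity vanishes, or is integrable in the plane, the flow obeys a Hamilton--Jacobi equation at large scales up to small errors. The centre of $m$ then moves almost on a straight line, and we reach $p>n/2$.

The nonlinear adjoint method is due to Evans \cite{Evans}. For its use with entropy estimates and rough sources in scalar Hamilton--Jacobi equations, see \cite{GPV,CG}. Our two-point functional is modelled on the interaction Morawetz functional for Schr\"odinger equations \cite{CKSTT}. The dyadic comparison of mean velocities in \S4.4 is in the spirit of the study of action minimizers in \cite{KKS}.

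\section{Parabolic argument and the adjoint problem}

In this section $\Omega$ is $\R^n$ or $\T^n$. Periodic functions are regarded as functions on $\R^n$. We set $\alpha=1/7$ and $Q_r=(-r^2,0]\times B_r$.

\subsection{Continuation of bounded solutions}

\begin{lemma}\label{interior}
If a regular solution satisfies $|u|\le1$ and $\phi\le1$ in $Q_1$, then
\[
\|(u,G,\omega)(0,\cdot)\|_{C^\alpha(B_{1/2})}\le C(n,\gamma).
\]
\end{lemma}

\begin{proof}
Lemma \ref{Lq}, applied to $\eqref{sys}_2$ with drift $u$, bounds $\nabla u$ in $L^6(Q_{3/4})$ and $u(0,\cdot)$ in $C^\alpha(B_{3/4})$. Hence $G$, $\omega$, $\phi u$, $u\cdot\nabla u$ and $\phi\dv u$ are bounded in $L^6(Q_{3/4})$. Now apply Lemma \ref{Lq} to the first two equations of \eqref{flux}.
\end{proof}

The next lemma uses the logarithmic argument of \cite{BKM,SWZ}.

\begin{lemma}\label{cont}
If $\oT<\infty$, then $|u(t)|_\infty+|\phi(t)|_\infty$ is unbounded on $[0,\oT)$.
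\end{lemma}

\begin{proof}
Suppose it is bounded. In this proof constants may depend on the solution. By \eqref{scaling} and Lemma \ref{interior}, $G$ and $\omega$ are bounded in $C^\alpha(\R^n)$ for $t\in[\oT/2,\oT)$. Put $y=e+\|\phi\|_{C^\alpha}$. As $\dv u=G+\phi$, Lemma \ref{log} gives $|\nabla u|_\infty\le C\log y$.

Let $X_1,X_2$ be two particle paths, $d=|X_1-X_2|$, and $h=\phi(t,X_1)-\phi(t,X_2)$. Then $|d'|\le|D(u)|_\infty d$, and $|h'|\le C(|h|+d^\alpha)$ by $\eqref{flux}_3$. Differentiating $h/d^\alpha$, integrating in time and taking the supremum over paths, we get
\[
y(t)\le C+C\int_{\oT/2}^t(1+|D(u)|_\infty)\,y\le C+C\int_{\oT/2}^ty\log y .
\]
So $y$ and $|\nabla u|_\infty$ are bounded. The $H^3$ energy estimates for \eqref{sys}, with Lemma \ref{moser}, read
\begin{align*}
\frac{d}{dt}\|\phi\|_3^2&\le C|\nabla u|_\infty\|\phi\|_3^2+C|\phi|_\infty\|\nabla u\|_3\|\phi\|_3,\\
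\frac{d}{dt}\|u\|_3^2+2\|\nabla u\|_3^2&\le C|\nabla u|_\infty\|u\|_3^2+C\|\nabla u\|_3\|\phi\|_3 .
\end{align*}
By the inequalities of Young and Gronwall, $\|(\phi,u)\|_3$ is bounded. This contradicts Theorem \ref{local}.
\end{proof}

\subsection{Rescaling near a singularity}
Both main theorems are proved by contradiction. Until the end of \S5 we assume that, for some $p\in(n/2,\infty)$,
\begin{equation}\label{assume}
\oT<\infty,\qquad \sup_{0\le t<\oT}|\phi(t)|_p\le C_0 .
\end{equation}
Fix $0<\tau<\min\{1,\oT/2\}$. For large $N$, Lemma \ref{cont} gives a first time $t_N$ at which $\max\{|u|_\infty,|\phi|_\infty^{1/2}\}=N$, and $t_N\to\oT$ as $N\to\infty$. Let $x_N$ be a point where this maximum is attained, and set
\[
(\tilde\phi,\tilde u)(t,x)=(N^{-2}\phi,N^{-1}u)(t_N+N^{-2}t,\,x_N+N^{-1}x),
\]
\begin{equation}\label{Se}
S=\tau N^2,\qquad \ep=C_0N^{n/p-2}.
\end{equation}
Note that $\ep$ is a constant times a negative power of $N$.

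From now on the positive constants $C$, $c$, $c_0$ are independent of $N$ and $\tau$, while $C_\tau$ is independent of $N$. We always take $N$ large, depending on the other parameters. The symbol $o(1)$ refers to $N\to\infty$ with those parameters fixed.

\begin{lemma}\label{resc}
The pair $(\tilde\phi,\tilde u)$ solves \eqref{sys}. For $-S\le t\le0$,
\begin{equation}\label{bounds}
|\tilde u|\le1,\quad 0\le\tilde\phi\le1,\quad |\curl\tilde u|\le C,\quad \|\tilde\phi(t)\|_{L^p(N\Omega)}\le\ep,
\end{equation}
where $N\Omega$ is $\R^n$ or a period cell of side $N$. Moreover,
\begin{equation}\label{past}
|\tilde u(-S)|_\infty\le C_\tau N^{-1},\qquad|\curl\tilde u(-S)|_\infty\le C_\tau N^{-2}.
\end{equation}
Finally, there is a centred Gaussian probability density $m_0$, independent of $N$ and $\tau$, such that after a translation in $x$,
\begin{equation}\label{nontriv}
\Big|\int_{\R^n}m_0\,\tilde u(0,\cdot)\Big|\ge c_0 .
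\end{equation}
\end{lemma}

\begin{proof}
The bounds $|\tilde u|\le1$ and $\tilde\phi\le1$ hold for $-S-1\le t\le0$. So \eqref{bounds} follows from Lemma \ref{interior} and \eqref{assume}. The time $-S$ corresponds to the original time $t_N-\tau\le\oT-\tau$, which gives \eqref{past}.

We claim that $|\tilde u(0,x_*)|\ge2c_0$ at some point $x_*$. This is clear if $|\tilde u(0,0)|=1$. Otherwise $\tilde\phi(0,0)=1$ is the maximum of $\tilde\phi$ over $t\le0$. At that point $\nabla\tilde\phi=0$ and $\tilde\phi_t\ge0$, so $\dv\tilde u\le0$ and $\dv\tilde u-\tilde\phi\le-1$. By Lemma \ref{interior}, $\dv\tilde u-\tilde\phi\le-\frac12$ at time $0$ on a ball $B$ of fixed radius. Integrating over $B$,
\[
\tfrac12|B|\le\int_B\tilde\phi(0,\cdot)+\int_{\partial B}|\tilde u(0,\cdot)|\le C\ep+C\max_{\partial B}|\tilde u(0,\cdot)| .
\]
As $\ep\to0$, the claim follows. Translate $x_*$ to the origin. Lemma \ref{interior} and $|\tilde u|\le1$ give $|\tilde u(0,x)-\tilde u(0,0)|\le C|x|^\alpha$ for all $x$. Hence \eqref{nontriv} holds if $m_0$ has a small fixed variance.
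\end{proof}

\subsection{The adjoint problem}
We now reverse time and drop the tildes. In the rest of the proof,
\[
(\phi,u)(s,x)\quad\text{stands for}\quad(\tilde\phi,\tilde u)(-s,x),\qquad 0\le s\le S,
\]
and $\omega=\curl u$. All integrals are over $\R^n$, also in the periodic case. The velocity equation becomes
\begin{equation}\label{Au}
\mathcal Au=\nabla\phi,\qquad \mathcal A=\partial_s-u\cdot\nabla+\Delta .
\end{equation}
Let $m$ solve
\begin{equation}\label{adj}
m_s=\Delta m+\dv(mu)\quad\text{in }(0,S]\times\R^n,\qquad m(0)=m_0 .
\end{equation}
By Lemma \ref{aronson}, $m(s)$ is a positive probability density. For each fixed $N$ it has Gaussian decay together with its derivatives, and $\log m$ grows at most quadratically. This justifies, by the usual cut-off argument, all integrations by parts below. In particular, for the functions $f$ of polynomial growth that we use,
\begin{equation}\label{dual}
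\frac{d}{ds}\int mf=\int m\,\mathcal Af .
\end{equation}
Taking $f=\langle x\rangle$ gives
\begin{equation}\label{moment}
\int m(s)|x|\le C(1+s).
\end{equation}
With $K(x)=e^{-|x|}$ we also have
\begin{equation}\label{gauss}
m(s)\le C\,K*m((s-1)_+),\qquad 0\le s\le S .
\end{equation}
For $s\ge1$ this is the kernel bound of Lemma \ref{aronson} over one unit of time. For $s\le1$ the same bound gives $m(s)\le CK\le CK*m_0$, since $m_0$ is a fixed Gaussian.

Define
\begin{align*}
W(s)&=\int_0^s\!\!\int m|\nabla u|^2,& J(s)&=\int_0^s\!\!\int\frac{|\nabla m|^2}{m},\\
H(s)&=\int_0^s\!\!\int m\phi^2,& F(s)&=\int_0^s\!\!\int\phi|\nabla m| .
\end{align*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
F\le(HJ)^{1/2},\qquad\int_0^s|\nabla m|_1\le(sJ(s))^{1/2}.
\end{equation}

\begin{lemma}\label{basic}
For $0\le s\le S$,
\begin{gather}
\Big|\int m(s)u(s)-\int m_0u(0)\Big|\le F(s),\label{mean}\\
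W(s)\le1+nH(s)+2F(s),\label{energy}\\
J(s)\le C\log(2+s)+(nsW(s))^{1/2}.\label{fisher}
\end{gather}
In particular,
\begin{equation}\label{Flower}
F(S)\ge c_0-o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Au} and \eqref{dual}, $\frac{d}{ds}\int mu=-\int\phi\nabla m$. This gives \eqref{mean}, and then \eqref{Flower} follows from \eqref{past} and \eqref{nontriv}.

Next, $\mathcal A(\frac12|u|^2)=|\nabla u|^2+u\cdot\nabla\phi$. Since $|u|\le1$,
\[
W(s)\le\frac12+\int_0^s\!\!\int\phi\,(m\dv u+u\cdot\nabla m)\le\frac12+(nHW)^{1/2}+F,
\]
which implies \eqref{energy}.

Finally, \eqref{adj} gives
\[
\frac{d}{ds}\int m\log m+\int\frac{|\nabla m|^2}{m}=\int m\dv u .
\]
Let $g$ be the probability density $c_n(1+s)^{-n}e^{-|x|/(1+s)}$. By Jensen's inequality and \eqref{moment},
\[
-\int m\log m\le-\int m\log g\le C\log(2+s).
\]
Since $\int_0^s\!\int m|\dv u|\le(nsW)^{1/2}$, we obtain \eqref{fisher}.
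\end{proof}

\section{Cauchy problem with vacuum}

In \S4.1 and \S4.2 we treat case (i) of Theorem \ref{cauchy}, so $\Omega=\R^3$ and $p>9/4$. Cases (ii) and (iii) are treated in \S4.3 and \S4.4.

\subsection{An interaction Morawetz estimate}
Set
\[
\theta=\frac{9}{4p}\in(0,1),\qquad\sigma=\frac{1-\theta}{4},\qquad\kappa=N^{-2/3}.
\]
Let $S_1$ be the largest number in $(0,S]$ such that
\begin{equation}\label{boot}
F(S_1)\le1,\qquad H(S_1)\le\kappa .
\end{equation}
Since $S\le N^2$, Lemma \ref{basic} gives
\begin{equation}\label{WJ}
W(S_1)\le C,\qquad J(S_1)\le CN .
\end{equation}

\begin{lemma}\label{mora}
$\displaystyle\int_0^{S_1}|m(s)|_2^2\,ds\le CN^{2\sigma}$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We choose two weights. For $z,w\in\R^3$ let
\[
a(z)=\sum_Ra_R(z),\qquad a_R(z)=(R^2+|z|^2)^{1/2},
\]
where $R$ runs over the powers of $2$ in $[1,N]$, and let
\[
\Phi(w)=N^{2\sigma}\ell^{1+\sigma},\qquad\ell=(\kappa^2+|w|^2)^{1/2}.
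\]
We only use $|w|\le2$, so $\kappa\le\ell\le3$. Direct calculation gives
\[
R^2a_R^{-3}\,\mathbb I_3\le\nabla^2a_R\le a_R^{-1}\,\mathbb I_3,\qquad-\Delta^2a_R=15R^4a_R^{-7},
\]
\[
\nabla^2\Phi=(1+\sigma)N^{2\sigma}\ell^{\sigma-1}\Big(\mathbb I_3-(1-\sigma)\frac{w\otimes w}{\ell^2}\Big).
\]
Therefore
\begin{equation}\label{weights}
\begin{gathered}
|\nabla a|+\jz|\nabla^2a|\le C\log N,\qquad\nabla^2\Phi\ge\sigma N^\sigma\ell^{-1}\mathbb I_3,\\
|\Phi|+|\nabla\Phi|+\kappa|\nabla^2\Phi|\le CN^{2\sigma}.
\end{gathered}
\end{equation}
Put $\mathcal Q=w\cdot\nabla^2a(z)w-4\Delta^2a(z)$. Each $a_R$ contributes a nonnegative amount to $\mathcal Q$. If $|z|\le N$, some $R$ in the sum satisfies $R\le\jz\le4R$, and so
\[
\mathcal Q\ge c\big(|w|^2\jz^{-1}+\jz^{-3}\big)\ge c\big(|w|\jz^{-2}+\jz^{-3}\big).
\]
If $|z|>N$, the last expression is at most $CN^{-2}$. Also $\kappa\jz^{-2}\le\kappa^3+\jz^{-3}$ and $\kappa^3=N^{-2}$. Hence, for all $z$ and all $|w|\le2$,
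\begin{equation}\label{coerc}
\ell\jz^{-2}+\jz^{-3}\le C(\mathcal Q+N^{-2}).
\end{equation}

\textbf{Step 2.} We derive the two-point identity. Let
\[
\mathcal B(z,w)=\Phi(w)-w\cdot\nabla a(z)-2\Delta a(z).
\]
From now on $z=x-y$, $w=u(s,x)-u(s,y)$, and $d\mu=m(s,x)m(s,y)\,dx\,dy$. Define $\mathcal M(s)=\iint\mathcal B(z,w)\,d\mu$. By \eqref{weights}, $|\mathcal M|\le CN^{2\sigma}$. Applying \eqref{dual} in both variables and using \eqref{Au}, we find, with summation over repeated indices,
\begin{align*}
\mathcal M'=\iint\Big\{&-w\cdot\nabla_z\mathcal B+2\Delta_z\mathcal B+2\mathcal B_{z_iw_j}\big(\partial_iu_j(x)+\partial_iu_j(y)\big)\\
&+\mathcal B_{w_jw_k}\big(\partial_iu_j(x)\partial_iu_k(x)+\partial_iu_j(y)\partial_iu_k(y)\big)\\
&+\nabla_w\mathcal B\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big)\Big\}\,d\mu .
\end{align*}
The terms $\pm2w\cdot\nabla\Delta a$ cancel, so that $-w\cdot\nabla_z\mathcal B+2\Delta_z\mathcal B=\mathcal Q$. The function $\mathcal B$ is even in $(z,w)$. Exchanging $x$ and $y$ in the terms evaluated at $y$, we obtain
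\begin{equation}\label{Mprime}
\mathcal M'=\iint\Big\{\mathcal Q+2\mathcal R-4\nabla^2a:\nabla u(x)+2\nabla_w\mathcal B\cdot\nabla\phi(x)\Big\}\,d\mu,
\end{equation}
where
\[
\mathcal R=\partial_iu(x)\cdot\nabla^2\Phi(w)\,\partial_iu(x)\ge\sigma N^\sigma\ell^{-1}|\nabla u(x)|^2 .
\]

\textbf{Step 3.} We estimate the last two terms of \eqref{Mprime}. By Young's inequality, \eqref{weights} and \eqref{coerc}, for large $N$,
\[
4|\nabla^2a:\nabla u(x)|\le\mathcal R+CN^{-\sigma}(\log N)^2\,\ell\jz^{-2}\le\mathcal R+\tfrac12(\mathcal Q+N^{-2}).
\]
After an integration by parts in $x$, the pressure term equals
\[
-2\iint\phi(x)\,\nabla_w\mathcal B\cdot\nabla m(x)\,m(y)\,dx\,dy+2\iint\phi(x)\big(\Delta a-\nabla^2\Phi:\nabla u(x)\big)\,d\mu .
\]
Here $|\nabla_w\mathcal B|\le CN^{2\sigma}$ and $\phi\Delta a\ge0$. The Cauchy--Schwarz inequality for the positive form $\nabla^2\Phi$ gives
\[
2\phi\,|\nabla^2\Phi:\nabla u(x)|\le\mathcal R+\phi^2\operatorname{tr}\nabla^2\Phi\le\mathcal R+CN^{2\sigma}\kappa^{-1}\phi^2 .
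\]
Altogether,
\[
\mathcal M'\ge\frac12\iint\mathcal Q\,d\mu-\frac12N^{-2}-CN^{2\sigma}\big(F'+\kappa^{-1}H'\big).
\]
Integrate over $(0,S_1)$ and use \eqref{boot}, \eqref{coerc} and $S_1\le N^2$. The result is
\[
\int_0^{S_1}\!\!\iint\jz^{-3}\,d\mu\,ds\le CN^{2\sigma}.
\]
Since $K*K\le C\jz^{-3}$, we have $|K*m|_2^2\le C\iint\jz^{-3}d\mu$. The lemma now follows from \eqref{gauss}.
\end{proof}

\subsection{Contradiction argument for general flows in $\R^3$}

\begin{lemma}\label{norms}
\[
\int_0^{S_1}\big(|m|_{9/2}+|\nabla m|_{9/5}\big)\,ds\le CN^{2/3+\sigma},\qquad\int_0^{S_1}|\nabla m|_1\,ds\le CN^{3/2}.
\]
\end{lemma}

\begin{proof}
The second bound follows from \eqref{CS} and \eqref{WJ}. For the first, let $Y=\int m^{-1/2}|\nabla m|^2$. By \eqref{adj},
\[
\frac{d}{ds}\int m^{3/2}+\frac34Y=\frac12\int m^{3/2}\dv u\le C|m|_2\Big(\int m|\nabla u|^2\Big)^{1/2}.
\]
Lemma \ref{mora} and \eqref{WJ} then give $\int_0^{S_1}Y\le CN^\sigma$. Sobolev's inequality for $m^{3/4}$ and H\"older's inequality give
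\[
|m|_{9/2}\le CY^{2/3},\qquad|\nabla m|_{9/5}\le Y^{1/2}|m|_{9/2}^{1/4}\le CY^{2/3}.
\]
It remains to note that $\int_0^{S_1}Y^{2/3}\le N^{2/3}\big(\int_0^{S_1}Y\big)^{2/3}$.
\end{proof}

We now improve both bounds in \eqref{boot}. By \eqref{Se}, $\ep=C_0N^{4\theta/3-2}$. The conjugate exponent of $p$ satisfies $1/p'=(1-\theta)+\frac59\theta$. Interpolation in space, H\"older's inequality in time and Lemma \ref{norms} yield
\begin{equation}\label{Fsmall}
F(S_1)\le\ep\int_0^{S_1}|\nabla m|_{p'}\le C\ep\,N^{\frac32(1-\theta)+(\frac23+\sigma)\theta}\le CN^{-\frac12(1-\theta)+\sigma}=CN^{-\sigma}.
\end{equation}
Next define $r$ by $1/r=(1-\theta)+\frac29\theta$. Then $r'=4p/7\ge p/2>1$, so Young's convolution inequality gives $|K*\phi^2|_{r'}\le C|\phi|_p^2\le C\ep^2$. By \eqref{gauss}, $|m|_1=1$ and Lemma \ref{norms},
\begin{align*}
H(S_1)\le C\ep^2\Big(1+\int_0^{S_1}|m|_r\Big)&\le C\ep^2N^{2(1-\theta)+(\frac23+\sigma)\theta}\\
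&\le C\kappa N^{-\frac43(1-\theta)+\sigma}\le C\kappa N^{-\sigma}.
\end{align*}
For large $N$ both inequalities in \eqref{boot} are therefore strict. As $F$ and $H$ are continuous, $S_1=S$. Then \eqref{Fsmall} contradicts \eqref{Flower}. So \eqref{assume} is impossible, and case (i) of Theorem \ref{cauchy} is proved.

\subsection{Hamilton--Jacobi structure for planar and irrotational flows}
We say that the rescaled solutions have \emph{property} (H) if there are functions $\Theta$, $\Pi$ and a divergence-free field $b$ on $[0,S]\times\R^n$ such that
\begin{gather}
u=\nabla\Theta+b,\qquad\Theta_s+\Delta\Theta=\tfrac12|u|^2+\phi+\Pi,\qquad\Theta(0,0)=0,\label{H1}\\
|b|\le C,\qquad|b(S)|_\infty\le C_\tau N^{-1},\label{H2}
\end{gather}
and, at each time and for each probability density $g\in W^{1,1}(\R^n)$,
\begin{equation}\label{H3}
\int g|b|\le C\Big(|\nabla g|_1+\frac1N\Big),\qquad\int g|\Pi|\le C\Big(|\nabla g|_1+\frac1N+\frac1{N^2}\int g|x|\Big).
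\end{equation}
The terms containing $N$ in \eqref{H3} are needed only on the torus.

\begin{lemma}\label{HJ}
Property {\rm(H)} holds in cases {\rm(ii)} and {\rm(iii)} of Theorem \ref{cauchy}.
\end{lemma}

\begin{proof}
In case (iii) the original vorticity solves the linear equation
\[
\omega_t+u\cdot\nabla\omega+\omega\dv u-\omega\cdot\nabla u=\Delta\omega
\]
with zero data, so it vanishes. Take $b=0$, $\Pi=0$ and a potential $\Theta$ of $u$ on $\R^3$. By \eqref{Au}, we get \eqref{H1} after adding a function of $s$ to $\Theta$.

In case (ii) the original vorticity solves $\omega_t+\dv(\omega u)=\Delta\omega$, so its $L^1$ norm does not increase. This norm is invariant under \eqref{scaling}. Hence $|\omega(s)|_1\le C$ for the rescaled solutions. Put
\[
b=\nabla^\perp\Delta^{-1}\omega,\qquad\Pi=\Delta^{-1}\dv(\omega u^\perp).
\]
Since $u\cdot\nabla u=\frac12\nabla|u|^2+\omega u^\perp$, equation \eqref{Au} and its curl read
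\[
u_s+\Delta u=\nabla(\tfrac12|u|^2+\phi)+\omega u^\perp,\qquad\omega_s+\Delta\omega=\curl(\omega u^\perp).
\]
The Helmholtz decomposition of $\omega u^\perp$ gives $b_s+\Delta b=\omega u^\perp-\nabla\Pi$. Thus the curl-free field $u-b$ satisfies $(\partial_s+\Delta)(u-b)=\nabla(\frac12|u|^2+\phi+\Pi)$, and \eqref{H1} follows as before. Because $|u|\le1$,
\[
|b(x)|+|\Pi(x)|\le C\int\frac{|\omega(y)|}{|x-y|}\,dy\le C|\omega|_1^{1/2}|\omega|_\infty^{1/2}.
\]
With \eqref{bounds} and \eqref{past}, this gives \eqref{H2}. In the plane $\dv(x/|x|)=1/|x|$, so $\int g(x)|x-y|^{-1}dx\le|\nabla g|_1$ for every $y$. This gives \eqref{H3}.
\end{proof}

The rest of this section uses only \S3 and property (H). It therefore applies to both $\R^n$ and $\T^n$. Put
\[
E(s)=\frac12\int_0^s\!\!\int m\Big|u+\frac{x}{1+s'}\Big|^2dx\,ds',\qquad\beta(s)=s^{-1/8}+\ep^{1/16}+\frac{\sqrt s}{N},
\]
and $\chi(s,x)=|x|^2/(2(1+s))$.

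\begin{lemma}\label{upper}
Assume {\rm(H)}. For $1\le s\le S$ we have $F(s)\le C\ep^{1/2}s$ and
\begin{equation}\label{up}
E(s)+\int m(s)\,(\Theta+\chi)(s)\le Cs\,\beta(s)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The integral of $\phi$ over any unit cube is at most $C\ep$, so $K*\phi\le C\ep$. By $\phi\le1$ and \eqref{gauss},
\begin{equation}\label{mphi}
H(s)\le\int_0^s\!\!\int m\phi\le C\ep s .
\end{equation}
From \eqref{CS} and \eqref{energy} we get $F\le C\ep^{1/2}(s+J)$ and $W\le1+C\ep^{1/2}(s+J)$. Then \eqref{fisher} gives $J\le C\sqrt s+C\ep^{1/4}(s+J)$. As $\ep$ is small, it follows that
\begin{equation}\label{Jsub}
J(s)\le C(\sqrt s+\ep^{1/4}s),\qquad\int_0^s|\nabla m|_1\le C(s^{3/4}+\ep^{1/8}s),
\end{equation}
and that $F(s)\le C\ep^{1/2}s$.

By \eqref{H1},
\[
\mathcal A(\Theta+\chi)=-\frac12\Big|u+\frac{x}{1+s}\Big|^2+\frac{n}{1+s}+\phi+\Pi+u\cdot b .
\]
Also $\int m_0(\Theta+\chi)(0)\le C$, since $\Theta(0,0)=0$ and $|\nabla\Theta|\le C$. By \eqref{dual}, the left side of \eqref{up} is at most
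\[
C+n\log(1+s)+\int_0^s\!\!\int m(\phi+|\Pi|+|b|).
\]
Use \eqref{H3} with $g=m$, together with \eqref{moment}, \eqref{mphi} and \eqref{Jsub}. This bounds the last expression by
\[
C\big(s^{3/4}+\ep^{1/8}s+sN^{-1}+s^2N^{-2}\big).
\]
Since $s/N\le\sqrt s$, we obtain \eqref{up}.
\end{proof}

The sign of $\phi$ gives a matching lower bound.

\begin{lemma}\label{lower}
Assume {\rm(H)}. For $1\le s\le S$ and $x\in\R^n$,
\begin{equation}\label{low}
(\Theta+\chi)(s,x)\ge-C\sqrt s\,\Big(1+\frac{|x|}{1+s}\Big)-C\,\frac{s|x|}{N^2}.
\end{equation}
Consequently $E(s)\le Cs\,\beta(s)^2$.
\end{lemma}

\begin{proof}
Fix $s$ and $x$. Put $R=\sqrt s\in[1,N]$ and $\xi=x/(1+s)$. A subscript $R$ denotes spatial convolution with a standard nonnegative mollifier supported in $B_R$. We have $|\Delta\Theta_R|=|\dv u_R|\le C/R$. By \eqref{H1}, Jensen's inequality and $\phi\ge0$,
\[
\partial_s\Theta_R\ge\tfrac12|u_R|^2-|\Pi_R|-C/R,\qquad\nabla\Theta_R=u_R-b_R .
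\]
Apply \eqref{H3} to translates of the mollifier. At the points $s'\xi$, $0\le s'\le s$, this gives $|b_R|\le C/R$ and $|\Pi_R|\le C/R+C|x|/N^2$. Since $\frac12|u_R|^2+\xi\cdot u_R\ge-\frac12|\xi|^2$,
\[
\frac{d}{ds'}\Theta_R(s',s'\xi)\ge-\frac12|\xi|^2-\frac{C(1+|\xi|)}{R}-\frac{C|x|}{N^2}.
\]
Integrate over $(0,s)$. As $|\nabla\Theta|\le C$, we have $|\Theta_R(0,0)|\le CR$ and $|\Theta_R(s,s\xi)-\Theta(s,x)|\le C(R+|\xi|)$. Also $\frac s2|\xi|^2\le\chi(s,x)$. This proves \eqref{low}.

Integrating \eqref{low} against $m(s)$ and using \eqref{moment}, we get $\int m(\Theta+\chi)\ge-Cs\beta(s)^2$. The bound on $E$ now follows from \eqref{up}.
\end{proof}

\subsection{Contradiction argument under property (H)}
Consider the averaged velocity
\[
v(s)=-\frac1{1+s}\int m(s)\,x .
\]
Since $\frac{d}{ds}\int mx=-\int mu$ and $\int m_0x=0$,
\begin{equation}\label{v}
v(s)=\frac1{1+s}\int_0^s\!\!\int mu,\qquad v'(s)=\frac1{1+s}\int m\Big(u+\frac{x}{1+s}\Big).
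\end{equation}
Fix $L\ge1$. Let $s_j=2^{-j}S$, and choose $k$ with $L\le s_k<2L$. The constants $C$ below do not depend on $L$.

First, $v(s_k)$ is not small. By the first identity in \eqref{v}, \eqref{mean}, \eqref{nontriv} and Lemma \ref{upper},
\begin{equation}\label{v1}
|v(s_k)|\ge\frac{s_k}{1+s_k}\big(c_0-F(2L)\big)\ge\frac{c_0}2-o(1).
\end{equation}

Second, $v(S)$ is small. By \eqref{past} and \eqref{H2}, $|\nabla\Theta(S)|_\infty\le C_\tau/N$. By \eqref{low}, $\Theta(S,0)\ge-C\sqrt S$. Hence Jensen's inequality, \eqref{up} and \eqref{moment} give
\[
\frac{1+S}{2}|v(S)|^2\le\int m(S)\chi(S)\le CS\beta(S)^2+C_\tau\frac SN .
\]
Since $\beta(S)=\sqrt\tau+o(1)$,
\begin{equation}\label{v2}
|v(S)|\le C\sqrt\tau+o(1).
\end{equation}

Third, $v$ varies little between $s_k$ and $S$. By the second identity in \eqref{v} and Lemma \ref{lower},
\[
|v(s_j)-v(s_{j+1})|\le\frac2{s_j}\big(s_jE(s_j)\big)^{1/2}\le C\beta(s_j),\qquad0\le j<k .
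\]
There are at most $C\log N$ such indices, and the first and last terms of $\beta(s_j)$ form geometric sequences. Therefore
\begin{equation}\label{v3}
|v(S)-v(s_k)|\le C\big(L^{-1/8}+\ep^{1/16}\log N+\sqrt\tau\big).
\end{equation}

Because $p>n/2$, we have $\ep^{1/16}\log N\to0$. Combining \eqref{v1}--\eqref{v3} and letting $N\to\infty$, we obtain
\[
c_0\le C\big(L^{-1/8}+\sqrt\tau\big).
\]
This is false for $L$ large and $\tau$ small. So \eqref{assume} is impossible whenever (H) holds. With Lemma \ref{HJ}, this completes the proof of Theorem \ref{cauchy}. \qed

\section{Periodic problem}

We now prove Theorem \ref{periodic}. As before, it suffices to rule out \eqref{assume}. The rescaled solutions have period $N$, while $m$ is a probability density on $\R^n$.

\subsection{General flows in $\T^3$}
Let $p\ge3$.

\begin{lemma}\label{tor}
$F(S)\le C\sqrt\tau+o(1)$.
\end{lemma}

\begin{proof}
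Let $Z$ be a period cell. By \eqref{bounds} and H\"older's inequality, $\|\phi\|_{L^3(Z)}\le\ep N^{1-3/p}=C_0/N$. By Sobolev's inequality on a cube of side $N$,
\[
\int_Zm\phi^2\le\|\phi\|_{L^3(Z)}^2\|\sqrt m\|_{L^6(Z)}^2\le\frac C{N^2}\int_Z\Big(\frac{|\nabla m|^2}m+\frac m{N^2}\Big).
\]
Sum over all cells and integrate in time. With $X=(J(S)+1)/N$ we get $H(S)\le CX/N$. Then \eqref{CS} and \eqref{energy} give $F(S)\le CX$ and $W(S)\le1+CX$. Since $S=\tau N^2$, inequality \eqref{fisher} becomes
\[
X\le CN^{-1}\log N+C\sqrt\tau\,(1+X)^{1/2}.
\]
Hence $X\le C\sqrt\tau+o(1)$, and the lemma follows.
\end{proof}

For small $\tau$, Lemma \ref{tor} contradicts \eqref{Flower}. This proves case (i).

\subsection{Planar and irrotational flows}

\begin{lemma}\label{HJper}
Property {\rm(H)} holds in cases {\rm(ii)} and {\rm(iii)} of Theorem \ref{periodic}.
\end{lemma}

\begin{proof}
Case (iii) is the same as in Lemma \ref{HJ}, since $\Theta$ is not required to be periodic.

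In case (ii) let $Z$ be a period cell. As before, $\|\omega(s)\|_{L^1(Z)}\le C$. With $\Delta^{-1}$ the periodic inverse Laplacian on functions of mean zero, put
\[
b=\nabla^\perp\Delta^{-1}\omega,\qquad\Pi_0=\Delta^{-1}\dv(\omega u^\perp),\qquad\Pi=\Pi_0+\frac x{N^2}\cdot\int_Z\omega u^\perp .
\]
The linear term accounts for the mean of $\omega u^\perp$. Thus again $b_s+\Delta b=\omega u^\perp-\nabla\Pi$, and \eqref{H1} follows. The linear term is bounded by $C|x|/N^2$.

Let $d(x)$ be the distance from $x$ to $N\mathbb Z^2$. The gradient of the periodic Green function is bounded by $C/d$. Hence
\[
|b(x)|+|\Pi_0(x)|\le C\int_Z\frac{|\omega(y)|}{d(x-y)}\,dy\le C|\omega|_\infty^{1/2},
\]
which gives \eqref{H2}. Take a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac13,\infty)$. The field $\zeta(d/N)\nabla d$ has length at most $1$ and divergence at least $1/d-C/N$. So, for every probability density $g\in W^{1,1}(\R^2)$ and every $y$,
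\[
\int\frac{g(x)}{d(x-y)}\,dx\le|\nabla g|_1+\frac CN .
\]
This gives \eqref{H3}.
\end{proof}

By \S4.4, \eqref{assume} is impossible in cases (ii) and (iii). Theorem \ref{periodic} is proved. \qed

\appendix
\section{Some basic lemmas}

The first lemma is the interior $W^{1,q}$ estimate for parabolic equations, combined with the parabolic Morrey embedding. We use it with $q=6>n+2$.

\begin{lemma}[\cite{Lieb}]\label{Lq}
Let $n\in\{2,3\}$, $0<r<R\le1$ and $|b|\le1$. Suppose that $v,\nabla v,f,g\in L^6(Q_R)$ and $v_t+b\cdot\nabla v-\Delta v=\dv f+g$ in $Q_R$. Then
\[
\|\nabla v\|_{L^6(Q_r)}+\sup_{-r^2<t\le0}\|v(t)\|_{C^{1/7}(B_r)}\le C(r,R)\,\|(v,f,g)\|_{L^6(Q_R)} .
\]
\end{lemma}

The second is a form of the logarithmic inequality of \cite{BKM}.

\begin{lemma}\label{log}
Let $0<\alpha<1$, let $u$ be a bounded vector field on $\R^n$, and let $f=(\dv u,\curl u)\in C^\alpha(\R^n)$. Then
\[
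|\nabla u|_\infty\le C\big(1+|u|_\infty+|f|_\infty\log(e+\|f\|_{C^\alpha})\big).
\]
\end{lemma}

Indeed, the low frequencies of $\nabla u$ are bounded by $C|u|_\infty$, and its $j$th dyadic block is bounded by $C\min\{|f|_\infty,2^{-j\alpha}\|f\|_{C^\alpha}\}$.

\begin{lemma}[\cite{Majda}]\label{moser}
For $f,g\in H^k\cap L^\infty(\Omega)$ and $i+j\le k$,
\[
\big||\nabla^if|\,|\nabla^jg|\big|_2\le C\big(|f|_\infty\|g\|_k+|g|_\infty\|f\|_k\big).
\]
\end{lemma}

The next lemma combines Aronson's bounds with the classical theory of fundamental solutions.

\begin{lemma}[\cite{Aronson,Friedman}]\label{aronson}
Let $u\in C([0,S];C^{1,1/2}_b(\R^n))$ with $|u|\le1$. The equation $m_s=\Delta m+\dv(mu)$ has a positive fundamental solution $\Gamma$ with $\int\Gamma(s,x;s',y)\,dx=1$, and
\[
\Gamma(s,x;s',y)\le\frac{C}{(s-s')^{n/2}}\exp\Big(-\frac{|x-y|^2}{C(s-s')}\Big),\qquad0<s-s'\le1,
\]
with $C=C(n)$. The solution with Gaussian initial data is classical and lies between two Gaussians on $[0,S]$. Its derivatives $m_s$, $\nabla m$, $\nabla^2m$ have Gaussian decay in $x$, locally uniformly for $s\in(0,S]$. The constants in the last two statements may depend on $u$ and $S$.
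\end{lemma}

Finally we recall why Theorem \ref{local} holds. Take $\nu=1$. Starting from $u^0=e^{t\Delta}u_0$, solve
\begin{gather*}
\phi^{k+1}_t+u^k\cdot\nabla\phi^{k+1}+(\gamma-1)\phi^{k+1}\dv u^k=0,\\
u^{k+1}_t-\Delta u^{k+1}=-u^k\cdot\nabla u^k-\nabla\phi^{k+1},
\end{gather*}
with data $(\phi_0,u_0)$. Then $\phi^{k+1}\ge0$, and for $T\le1$ the linear estimates give
\begin{gather*}
\sup_{[0,T]}\|\phi^{k+1}\|_3\le\|\phi_0\|_3\exp\Big(C\int_0^T\|u^k\|_4\Big),\\
\sup_{[0,T]}\|u^{k+1}\|_3^2+\int_0^T\|u^{k+1}\|_4^2\le C\|u_0\|_3^2+C\int_0^T\big(\|u^k\|_3^4+\|\phi^{k+1}\|_3^2\big).
\end{gather*}
So the iterates are bounded on an interval whose length depends only on $\|(\phi_0,u_0)\|_3$. On such an interval, shortened if necessary, their differences contract in $L^\infty L^2\times(L^\infty L^2\cap L^2H^1)$. The same estimate gives uniqueness. Continuity in $H^3$ follows from the linear equations satisfied by the limit, and the lower bound on the existence time gives the last assertion of the theorem. Conservation of mass follows from $\rho(t,X(t,x))\det\nabla_xX(t,x)=\rho_0(x)$, where $X$ is the flow of $u$.

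\end{document}
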